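\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}

\title[Undecidability of link-homotopy]{Undecidability and hardness of link-homotopy}
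\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Habegger and Lin, one can decide whether two links in the 3-sphere are link-homotopic. We prove that this is impossible in the solid torus, and in every compact oriented 3-manifold with infinite fundamental group. In fact every recursively enumerable equivalence relation reduces to link-homotopy of links with a fixed number of null-homotopic components. For links in the 3-sphere, the same construction shows that link-homotopy is PSPACE-hard. As applications, we show that there is no complete set of computable link-homotopy invariants when the fundamental group is infinite, and that the problem in the 3-sphere becomes undecidable if one component is forbidden to cross itself.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, $M$ is a compact connected oriented 3-manifold, possibly with boundary, and a link is an ordered, oriented, piecewise linear link in its interior. \textit{Link-homotopy} is the equivalence relation in which each component may pass through itself but not through the others. Milnor \cite{Mi} introduced it for links in general 3-manifolds, and he classified links in $S^3$ with at most three components by numerical invariants. Levine \cite{Le} classified 4-component links in $S^3$. For any number of components, Habegger and Lin proved the following.

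\begin{theorem}[\cite{HL}]\label{HLthm}
There is an algorithm which decides whether two links in $S^3$ are link-homotopic.
\end{theorem}

Much of the later work aims to make this classification explicit. Kotorii and Mizusawa \cite{KM1} described the 4-component classes by Habiro's claspers \cite{Ha}, as 12-tuples of integers modulo eight moves. They found complete sets of directly comparable invariants for several families, and reduced the general comparison to linear Diophantine equations. The 5-component case was treated in \cite{KM2} and, for vanishing linking numbers, by Graff \cite{Gr}. The algorithm has been implemented for four and five components \cite{KM3}. Behind these results is the question of whether link-homotopy can be classified by invariants which are simply evaluated and compared, as in Milnor's theorem; see \cite{CKS,KM1}.

In this paper we show that there are strong limits to any such classification. Our main result says that Theorem \ref{HLthm} fails in every manifold with infinite fundamental group. For algorithmic questions we fix a triangulation of $M$ and give links as polygons with rational vertices.

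\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. Suppose that $\pi_1(M)$ is infinite, and let $E$ be a recursively enumerable equivalence relation on $\mathbb{N}$. Then there is a computable sequence $L_0,L_1,L_2,\dots$ of $n_0$-component links in $M$, with null-homotopic components, such that
$$L_x\text{ and }L_y\text{ are link-homotopic}\iff x\mathrel{E}y.$$
In particular, no algorithm decides whether two $n_0$-component links in $M$ are link-homotopic.
\end{theorem}

The theorem applies to the solid torus, to $S^1\times S^2$, to thickened surfaces of positive genus and to hyperbolic manifolds. Link-homotopy is itself recursively enumerable, so it is as complicated as such a relation can be. For instance, the isomorphism problem for finitely presented groups reduces to link-homotopy in the solid torus.

In $S^3$ our construction gives a lower bound for every algorithm as in Theorem \ref{HLthm}.

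\begin{theorem}\label{pspace}
The problem of deciding whether two link diagrams represent link-homotopic links in $S^3$ is PSPACE-hard under polynomial-time many-one reductions. This remains true for closures of pure braids.
\end{theorem}

The number of components is not bounded in Theorem \ref{pspace}.

\begin{remark}
The classical decision problems for 3-manifolds and their groups have positive solutions; see \cite{AFW}. Several problems about links are NP-hard, among them finding a given sublink and computing the unlinking number \cite{La,KT,MRST}, and minimizing the crossing number in a link-homotopy class \cite{MSS}. We know of no earlier undecidability or hardness result for the link-homotopy relation itself.
\end{remark}

The links in both theorems are obtained from one link by Brunnian modifications which involve all the components. Such a modification is recorded by a linear combination of trees. The linking of proper sublinks makes this record ambiguous, in the way that the numbers of $C_3$-trees in \cite{KM1} are ambiguous in the presence of $C_1$- and $C_2$-trees. We choose the sublinks so that the ambiguity acts on trees as the instructions of a machine act on its configurations. The main difficulty is to show that link-homotopy causes no further identifications. We do this by taking the logarithm of the automorphism induced by a link-homotopy and evaluating a cup product on the boundary of the link exterior.

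The description of Milnor invariants by trees is due to Bar-Natan \cite{BN} and Habegger and Masbaum \cite{HM}. Trees decorated by a fundamental group, with relations coming from trees of lower order, appear in the work of Schneiderman and Teichner \cite{ST} on 4-manifolds. On the computational side we use counter machines \cite{Min}, Conway's encoding of them by maps which are affine on residue classes \cite{Co}, and symmetric computation \cite{LP}.

In Section \ref{trees} we build a link from a family of trees. Section \ref{criteria} gives a sufficient condition and a necessary condition for two modifications of this link to be link-homotopic. In Section \ref{machines} we simulate machines by links, and in Section \ref{proofs} we prove Theorems \ref{main} and \ref{pspace}. Section \ref{appl} contains applications and an example.

\section{Trees and model links}\label{trees}

Put $\pi=\pi_1(M)$. From now on all link components are null-homotopic in $M$. They are indexed by elements of a set $C$ of $n\geq3$ \textit{colors}, and $L_S$ is the sublink of $L$ with colors in $S\subset C$. In a group, $[a,b]=aba^{-1}b^{-1}$, and $\gamma_k$ is the $k$-th term of the lower central series.

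\subsection{Trees}
A \textit{letter} of color $i$ is a symbol $X_{i,g}$ with $g\in\pi$. We put $X_i=X_{i,1}$. Let $\cA$ be the free associative $\Q$-algebra on the letters, modulo the monomials in which a color occurs twice. It is the direct sum of the subspaces $\cA_S$ spanned by the monomials with color set $S$. Let $J=\bigoplus_{S\neq\emptyset}\cA_S$. The group $\pi$ acts on $\cA$ by $g\cdot X_{i,h}=X_{i,gh}$.

Let $\fL\subset\cA$ be the Lie ring generated by the letters. Then $\fL_S=\fL\cap\cA_S$ is the part of the free Lie ring in which each color of $S$ occurs once and no other color occurs. For $u_1,\dots,u_k,v\in\fL$ we write
$$\ad(u_1u_2\cdots u_k)v=[u_1,[u_2,\dots,[u_k,v]\dots]].$$
For any $i\in S$, the group $\fL_S$ is spanned by such brackets of letters in which the last letter $v$ has color $i$.

For $T\subset C$ with $|T|\geq2$, let $\cT_T$ be the abelian group generated by symbols $\la u,v\ra$, where $u\in\fL_S$ and $v\in\fL_{T\setminus S}$, subject to bilinearity and
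$$\la u,v\ra=\la v,u\ra,\qquad \la[u,v],w\ra=\la u,[v,w]\ra.$$
This is the usual group of unitrivalent trees modulo the AS and IHX relations, with leaves labeled by letters, one of each color in $T$. We call its elements \textit{trees with support $T$}.

Rooting at the leaf of color $i$ writes $\Phi\in\cT_T$ uniquely as $\sum_X\la X,\partial_X\Phi\ra$, where $X$ runs over the letters of color $i$ and $\partial_X\Phi\in\fL_{T\setminus\{i\}}$. The Jacobi identity gives $\sum_X[X,\partial_X\Phi]=0$, where the sum is now over the letters of all colors. We put
$$\partial_i\Phi=\sum_{g\in\pi}g^{-1}\cdot\partial_{X_{i,g}}\Phi .$$

\subsection{Reduced groups}
For each component of a link $L$ we fix a path to the basepoint. It gives a meridian $m_i$ and a longitude $l_i$. The \textit{reduced group} $\cG(L)$ is the largest quotient of $\pi_1(M\setminus L)$ in which the normal closure $N_i$ of each $m_i$ is abelian. The kernel of $\cG(L)\to\pi$ is $N=\prod_iN_i$, and $l_i\in N$. We write $\bar c\in\pi$ for the image of $c\in\cG(L)$. Since $N_j$ is abelian and normal,
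\begin{equation}\label{modN}
\text{for $x\in N_j$, the commutator $[x,u]$ depends only on $u$ modulo $N_j$.}
\end{equation}
Also $\gamma_{k+1}N=1$ if $L$ has $k$ components.

We use the following two results of Milnor. He works in open manifolds, so we apply them to the interior of $M$ with a point removed.

\begin{theorem}[{\cite[Theorems 2 and 3]{Mi}}]\label{milnor}
\leavevmode
\begin{enumerate}
\item A link-homotopy from $L$ to $L'$ induces an isomorphism $\cG(L)\to\cG(L')$ which commutes with the projections to $\pi$. For some $c_i\in\cG(L')$, it sends $m_i$ to $c_im'_ic_i^{-1}$ and $l_i$ into $c_il'_ic_i^{-1}N'_i$.
\item If two knots $K,K'\subset M\setminus L$ represent conjugate elements of $\cG(L)$, then $L\cup K$ and $L\cup K'$ are link-homotopic.
\end{enumerate}
\end{theorem}

The group $N/\gamma_2N$ is the first homology of the complement of the preimage of $L$ in the universal cover of $M$. This preimage consists of null-homologous circles. Hence $N/\gamma_2N$ is free abelian on their meridians, and we identify it with $\bigoplus_i\Z[\pi]X_i$. The meridian $cm_ic^{-1}$ has class $X_{i,\bar c}$, which we call its \textit{label}. Replacing brackets of letters by commutators of meridians with those labels defines $\pi$-equivariant homomorphisms
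$$\ev\colon\fL_S\to\gamma_{|S|}N/\gamma_{|S|+1}N .$$

\subsection{Brunnian braids}
Consider a pure braid on $k\geq2$ strands, labeled by letters of distinct colors. Suppose that it is \textit{Brunnian}, that is, it becomes trivial when any strand is deleted. For each strand $X$, the braid can be combed so that only $X$ moves. This strand then traces a word in the meridians of the others, and the word becomes trivial when any one of these meridians is set equal to $1$. So the word lies in $\gamma_{k-1}$ of the free group, and its class modulo $\gamma_k$ is a multilinear Lie element $\ell_X$.

Send the meridian of each strand $X$ at the bottom of the braid to $1+X\in\cA$. The longitude of $X$ goes to $1+\ell_X$, up to terms containing $X$. So the meridian at the top goes to
\begin{equation}\label{top}
1+X+[X,\ell_X].
\end{equation}

\begin{lemma}\label{braidtree}
There is a unique tree $\Phi$ on the given letters with $\ell_X=\partial_X\Phi$ for every strand $X$. Every tree on these letters comes from a Brunnian braid.
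\end{lemma}

\begin{proof}
The product of the meridians is the same at the top and at the bottom, so $\sum_X[X,\ell_X]=0$. Let $Z$ be the last strand and put $\Phi=\la Z,\ell_Z\ra$. For $X\neq Z$ write $\ell_X-\partial_X\Phi=\ad(f_X)Z$ with $f_X\in\cA$. Then $\sum_X\ad(Xf_X)Z=0$. The monomials ending in $Z$ give $\sum_XXf_X=0$, so every $f_X$ is zero. For the second statement, let $Z$ trace a suitable product of iterated commutators.
\end{proof}

A \textit{box} for a link is a ball $D^2\times[0,1]\subset M$, compatibly oriented and joined to the basepoint by a path, which meets the link in upward vertical strands. The standard meridians give each strand a label. We can \textit{insert} a pure braid in a box in place of the vertical strands.

\begin{lemma}\label{insert}
Let $L$ have color set $T$, with $|T|=k$. Let $L'$ be obtained from $L$ by inserting Brunnian braids in disjoint boxes, each of which has one strand of every color. Let $\Phi$ be the sum of their trees.
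\begin{enumerate}
\item For each $i\in T$, an isotopy in the boxes takes $L'$ to $L_{T\setminus\{i\}}\cup K$, where $K$ represents $l_i\ev(\partial_i\Phi)$ in $\cG(L_{T\setminus\{i\}})$.
\item The identity outside the boxes induces an isomorphism $\cG(L')/\gamma_kN'\cong\cG(L)/\gamma_kN$. It sends $m'_i$ to $m_i$ and $l'_i$ into $l_i\ev(\partial_i\Phi)N_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Comb each braid so that only its strand $X=X_{i,g}$ of color $i$ moves. The $i$-th component is then multiplied by $c^{-1}\ev(\ell_X)c$ for some $c$ with $\bar c=g$. This element equals $\ev(g^{-1}\cdot\ell_X)$, and it is central in the subgroup $N$ of $\cG(L_{T\setminus\{i\}})$. The product over all boxes is $\ev(\partial_i\Phi)$.

(2) Both groups are quotients of the fundamental group of the complement of $L$ and the boxes. For $L$, each top meridian in a box is identified with the bottom meridian $x$ of the same strand. For $L'$ it is identified with $\lambda^{-1}x\lambda$, where $\lambda$ is the longitude of the strand. Now $\lambda$ is a product of conjugates of $x^{\pm1}$ and commutators of weight at least $k-1$ in meridians. So it commutes with $x$ in both groups, and the two quotients agree. The statement about $l_i'$ follows from (1).
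\end{proof}

\subsection{Model links}
Let $\cF$ be a finite family of trees whose supports are distinct proper subsets of $C$. We construct a link $L=L(\cF)$.

Start with a trivial link $U$ bounding disjoint disks $D_i$, $i\in C$. Then $\pi_1(M\setminus U)$ is the free product of $\pi=\pi_1(M\setminus\bigcup D_i)$ and the free group on the $m_i$. Write each $\Phi\in\cF$ as a sum of terms, each of which uses one letter of each color in the support. Choose an embedded star, centered near the basepoint, with one leg for each letter $X_{i,g}$ occurring in these terms. The leg follows a loop representing $g$ and then the path to the $i$-th component, and it meets the disks only at its endpoint. We take the stars to be disjoint. A regular neighborhood of the star is a box whose strands have meridians $gm_ig^{-1}$.

In this box we insert one braid for each term of $\Phi$. The braid brings the strands of that term to the left, in front of the other strands, applies a Brunnian braid with that term as its tree, and returns the strands the same way. The resulting link is $L$.

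For $\tau\in\cT_C$, let $L(\tau)$ be a link obtained from $L$ by inserting $n$-strand Brunnian braids whose trees add up to $\tau$. By Lemma \ref{insert} (1) and Theorem \ref{milnor} (2), its link-homotopy class depends only on $L$ and $\tau$.

\begin{definition}
Let $\Phi\in\cF$ have support $T$. A color $i\in T$ is \textit{exposed} in $\Phi$ if no other member of $\cF$ has a support $T'$ with $i\in T'\subset T$.
\end{definition}

\begin{lemma}\label{exposed}
If $i$ is exposed in $\Phi$, then the $i$-th component of $L$ represents $\ev(\partial_i\Phi)$ in $\cG(L_{T\setminus\{i\}})$.
\end{lemma}

\begin{proof}
In $L_T$, the braids of the trees whose supports are not contained in $T$ become trivial. The remaining boxes, other than that of $\Phi$, miss $D_i$. So without the braids of $\Phi$, the $i$-th component bounds a disk in the complement of the others. Now apply Lemma \ref{insert} (1) to the Brunnian braids of $\Phi$.
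\end{proof}

For $i\neq j$ define $\lk_{ij}\in\Z[\pi]$ by $\partial_i\Phi=\lk_{ij}\cdot X_j$ if some $\Phi\in\cF$ has support $\{i,j\}$, and by $\lk_{ij}=0$ otherwise. By the proof above, the class of $l_i$ in $N/\gamma_2N$ is $\sum_{j\ne i}\lk_{ij}\cdot X_j$ modulo $\Z[\pi]X_i$.

\section{Two criteria for link-homotopy}\label{criteria}

We fix $\cF$ and $L=L(\cF)$.

\subsection{Moves}
Let $\fR$ be the ideal of $\fL$ generated by the elements
$$g\cdot[X_i,\partial_i\Phi]\qquad(g\in\pi,\ \Phi\in\cF,\ i\text{ exposed in }\Phi).$$
Let $\cR\subset\cT_C$ be the subgroup generated by the trees $\la u,v\ra$ with $u\in\fR$.

\begin{proposition}\label{moves}
If $\tau-\tau'\in\cR$, then $L(\tau)$ and $L(\tau')$ are link-homotopic.
\end{proposition}

\begin{proof}
For each $\Phi\in\cF$ choose a color $k$ outside its support $T$. By the defining relations of $\cT_C$, the group $\cR$ is generated by the translates of the trees
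$$\la X_{k,h},v\ra,\qquad v=\ad(Z_s\cdots Z_1X_i)\,\partial_i\Phi,$$
where $i$ is exposed in $\Phi$ and $Z_1,\dots,Z_s$ are letters, one of each color outside $T\cup\{k\}$. We may assume that $\tau-\tau'$ is one such generator. Then $\partial_k(\tau-\tau')$ is a translate of $v$. By Lemma \ref{insert} (1) and Theorem \ref{milnor} (2), it suffices to show that $\ev(v)=1$ in $\cG(L_{C\setminus\{k\}})$.

In this group choose meridians $z_j$ with labels $Z_j$, and put
$$f(u)=[z_s,\dots,[z_1,[m_i,u]]\dots].$$
By repeated use of \eqref{modN}, $f(u)$ depends only on the image of $u$ in $\cG(L_{T\setminus\{i\}})$. Let $\lambda\in\gamma_{|T|-1}N$ represent $\ev(\partial_i\Phi)$. By Lemma \ref{exposed}, $\lambda$ and $l_i$ have the same image in $\cG(L_{T\setminus\{i\}})$. Since $m_i$ commutes with $l_i$, we get $\ev(v)=f(\lambda)=f(l_i)=1$.
\end{proof}

\begin{remark}
For 4-component links in $S^3$, the moves with $|T|=2$ correspond to the commutators in \cite[Table 3]{KM1}. When the linking numbers vanish, the moves with $|T|=3$ correspond to the moves $\psi_{ij}$ there.
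\end{remark}

\subsection{An obstruction}
By a \textit{trace} we mean a $\pi$-invariant linear map $\tr\colon\cA\to\Q$ which vanishes on $\cA_S$ for $S\neq C$ and satisfies $\tr(uv)=\tr(vu)$. It defines a homomorphism on $\cT_C$ by $\tr\la u,v\ra=\tr(uv)$. Its \textit{radical}
$$I=\{u\in J\mid \tr(uv)=0\text{ for all }v\in J\}$$
is a $\pi$-invariant two-sided ideal. It is graded by color sets and contains $\cA_C$.

\begin{definition}
A tree $\Phi$ is \textit{flat} for $\tr$ if $[X,\partial_X\Phi]\in I$ for every letter $X$.

The family $\cF$ is \textit{rigid} if, whenever elements $g_i\in\pi$ satisfy $\lk_{ij}g_j=g_i\lk_{ij}$ for all $i\ne j$, the $g_i$ are all equal to one central element of $\pi$.
\end{definition}

\begin{lemma}\label{flat}
The tree $\Phi=\la u,v\ra$ is flat in each of the following cases.
\begin{enumerate}
\item Both $u$ and $v$ lie in $I$.
\item Every letter of $u$ commutes modulo $I$ with every letter of $v$.
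\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, let $X$ be a letter of $u$. Then $[X,\partial_X\Phi]$ is a linear combination of elements $\ad(Xu_1\cdots u_k)v$, where $k\geq0$ and the $u_j$ are brackets of letters of $u$. In both cases these elements lie in $I$.
\end{proof}

\begin{proposition}\label{obstruction}
Suppose that $\cF$ is rigid and that all its members are flat for $\tr$. If $L(\tau)$ and $L(\tau')$ are link-homotopic, then $\tr(\tau)=\tr(\tau')$.
\end{proposition}

\begin{proof}
Put $\bar\cA=\cA/I$ and $\bar J=J/I$, so that $\bar J^{\,n}=0$. Put $G=\cG(L)/\gamma_nN$. We keep the notation $N$ and $N_i$ for the images of these subgroups in $G$.

\textit{Step 1: a representation.} Map $\pi_1(M\setminus U)$ to the group $(1+\bar J)\rtimes\pi$ by the identity on $\pi$ and by $m_i\mapsto1+X_i$. In the box of a tree $\Phi$ with support $T$, the meridian of the strand $X$ goes to $1+X$. We follow these images upward through the inserted braids.

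Elements of $\bar\cA_T$ annihilate every letter in the box. So adding such elements to the images does not affect the conjugations at the crossings. In the braid for one term $\Phi'$ of $\Phi$, the strands outside that term are therefore conjugated and then conjugated back. By \eqref{top}, each strand $X$ of the term gains the summand $[X,\partial_X\Phi']\in\bar\cA_T$. At the top of the box the meridian of $X$ has image $1+X+[X,\partial_X\Phi]$, which is $1+X$ by flatness.

Thus the homomorphism given outside the boxes extends to
$$\rho\colon\pi_1(M\setminus L)\to(1+\bar J)\rtimes\pi .$$
It commutes with the projections to $\pi$, and $\rho(m_i)=1+X_i$. Loops in $\partial M$, joined to the basepoint away from the disks and the boxes, are sent into $\pi$. The ideal generated by the letters of one color has square zero, and $\bar J^{\,n}=0$, so $\rho$ factors through $G$. For $v\in\fL_{C\setminus\{i\}}$ we have $\rho(\ev(v))=1+v$.

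\textit{Step 2: a unipotent automorphism.} Put $\beta_i=\ev(\partial_i\tau)$ and $\beta_i'=\ev(\partial_i\tau')$. These lie in $\gamma_{n-1}N$, which is central in $N$. Theorem \ref{milnor} (1) and Lemma \ref{insert} (2) give an automorphism $\theta$ of $G$, inducing the identity of $\pi$, and elements $c_i\in G$ with
$$\theta(m_i)=c_im_ic_i^{-1},\qquad\theta(l_i\beta_i)\in c_il_i\beta'_ic_i^{-1}N_i .$$
On $N/\gamma_2N$ the map $\theta$ is $\Z[\pi]$-linear and sends $X_j$ to $\bar c_j\cdot X_j$. Since $n\ge3$, the second formula gives $\lk_{ij}\bar c_j=\bar c_i\lk_{ij}$. By rigidity the $\bar c_i$ are all equal to one central element. After composing $\theta$ with an inner automorphism, we may therefore assume that $c_i\in N$ for all $i$, and $\theta$ still induces the identity of $\pi$.

Now $\theta$ is the identity on $N/\gamma_2N$, and hence on $\gamma_{n-1}N$. Put $\theta_i(x)=c_i^{-1}\theta(x)c_i$ and $b_i=\ev(\partial_i(\tau'-\tau))$. Then
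\begin{equation}\label{peri}
\theta_i(m_i)=m_i,\qquad\theta_i(l_i)\in l_ib_iN_i,\qquad\theta_i(b_i)=b_i .
\end{equation}

\textit{Step 3: its logarithm.} Let $\mathfrak a$ be the kernel of $\Q[G]\to\Q[\pi]$. Put $\Lambda=\Q[G]/\mathfrak a^n$, and let $\mathfrak n\subset\Lambda$ be the image of the augmentation ideal of $\Q[N]$. The map $\rho$ extends to a ring homomorphism from $\Lambda$ to the skew group algebra $\bar\cA\rtimes\pi$, and $\rho(\mathfrak n)\subset\bar J$.

Since $\theta$ and $\theta_i$ induce the identity on $\pi$ and on $N/\gamma_2N$, they induce the identity on every $\mathfrak a^k/\mathfrak a^{k+1}$. So $\Delta=\log\theta$ and $\Delta_i=\log\theta_i$ are given by finite sums and are derivations of $\Lambda$. Conjugation by $c_i$ is $\exp(\ad\log c_i)$, with $\log c_i\in\mathfrak n$. Moreover $\Delta$ preserves $\mathfrak n$, and $[\Delta,\ad v]=\ad(\Delta v)$. The Baker--Campbell--Hausdorff formula therefore gives
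\begin{equation}\label{inner}
\Delta_i=\Delta+\ad\xi_i\quad\text{for some }\xi_i\in\mathfrak n .
\end{equation}

Let $G$ act on $\bar J$ by conjugation through $\rho$. For $x\in G$ the elements $\Delta x$ and $\Delta_ix$ lie in $\mathfrak nx$. Hence
$$\delta(x)=\rho(\Delta x)\rho(x)^{-1}\quad\text{and}\quad\delta_i(x)=\rho(\Delta_ix)\rho(x)^{-1}$$
take values in $\bar J$. They are 1-cocycles by the Leibniz rule, and they are cohomologous by \eqref{inner}. By \eqref{peri} we have $\Delta_im_i=0$, and $\Delta_il_i=l_i\log b_i$ modulo the ideal generated by $N_i-1$. The element $\rho(\log b_i)=\partial_i(\tau'-\tau)$ is central in $\bar\cA$, and $\rho(l_i)\in1+\bar J$. Consequently
\begin{equation}\label{delta}
\delta_i(m_i)=0,\qquad\delta_i(l_i)=\partial_i(\tau'-\tau)+(\text{terms containing the color }i).
\end{equation}

\textit{Step 4: a cup product.} Fix a color $k$. Let $\Theta$ be the derivation of $\bar\cA\rtimes\pi$ which fixes the monomials containing the color $k$ and kills $\pi$ and the other monomials. Then
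$$\varepsilon(x)=\Theta(\rho(x))\rho(x)^{-1}$$
is another 1-cocycle with values in $\bar J$. It satisfies $\varepsilon(m_k)=X_k$ and $\varepsilon(m_i)=0$ for $i\neq k$. By Step 1 it vanishes on each component of $\partial M$.

The pairing $(u,v)\mapsto\tr(uv)$ on $\bar J$ is well defined and $G$-invariant. So $\delta\smile\varepsilon$ defines a class in the second rational cohomology of the exterior of $L$. The exterior is compact and oriented, so the values of this class on the boundary components add up to zero. The components of $\partial M$ contribute nothing. On the $i$-th boundary torus we may replace $\delta$ by $\delta_i$, and the value is, up to sign,
$$\tr\bigl(\delta_i(m_i)\,(m_i\cdot\varepsilon(l_i))\bigr)-\tr\bigl(\delta_i(l_i)\,(l_i\cdot\varepsilon(m_i))\bigr).$$
For $i\ne k$ this is zero, by \eqref{delta}. Hence it is also zero for $i=k$. Since $l_k$ commutes with $m_k$, we have $l_k\cdot X_k=X_k$. Using \eqref{delta} and the $\pi$-invariance of the trace, we conclude that
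$$0=\tr\bigl(\partial_k(\tau'-\tau)\,X_k\bigr)=\tr(\tau')-\tr(\tau).$$
\end{proof}

\section{Machines and links}\label{machines}

Fix $t\in\pi$ which either has infinite order or is trivial. Put $H=\Z$ in the first case and $H=0$ in the second. We write $u^{(p)}=t^p\cdot u$ for $p\in\Z$. In this section the name of a color $i$ also denotes its letter $X_i$.

\begin{definition}\label{machine}
A \textit{machine} consists of a graph $\Gamma$ with vertex set $\{1,\dots,d\}$, $d\geq1$, and a finite nonempty set of rules, defined below.

A \textit{state} is a word containing each of $1,\dots,d$ exactly once, taken up to exchanging consecutive symbols which are joined in $\Gamma$. A \textit{configuration} is a triple $(\mu;p,q)$, where $\mu$ is a state and $p,q\in H$.

A \textit{rule} consists of two orderings $\nu,\nu'$ of the same subset of $\{1,\dots,d\}$ and two elements $k,k'\in H$. It is declared to be \textit{left} or \textit{right}, and \textit{free} or \textit{tested}. It relates
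\begin{align*}
(\nu\omega;\,x+k,\,q)&\sim(\nu'\omega;\,x+k',\,q)&&\text{if it is a left rule},\\
(\omega\nu;\,p,\,x+k)&\sim(\omega\nu';\,p,\,x+k')&&\text{if it is a right rule}.
\end{align*}
Here $\omega$ is any ordering of the remaining symbols, and $p,q\in H$ are arbitrary. For a free rule $x\in H$ is arbitrary, and for a tested rule $x=0$. We also write $\sim$ for the equivalence relation generated by the rules.
\end{definition}

The aim of this section is the following theorem.

\begin{theorem}\label{simulate}
Given a machine with $d$ symbols and $r$ rules, put $s=d+r+1$. There are a family $\cF$ on $n=12s+3$ colors and trees $\tau_\kappa\in\cT_C$, indexed by the configurations, such that $L(\tau_\kappa)$ and $L(\tau_{\kappa'})$ are link-homotopic if and only if $\kappa\sim\kappa'$.
\end{theorem}

The numbers $p$ and $q$ will be the positions of two letters along $t$. They may be far apart, while each tree in $\cF$ involves only nearby letters. So we first construct a Lie element which can be translated freely and can carry information between them.

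\subsection{A translation-invariant element}
Let $K$ consist of eleven colors $y_0,y_0',\dots,y_4,y_4',z$. For $i=5p+j$ with $p\in\Z$ and $0\le j\le4$, put
$$W_i=[y_j,y_j']^{(p)},\qquad z_i=z^{(p)},$$
$$\eta_i=\ad(W_{i-2}W_{i-3}W_{i-4})z_i-\ad(W_{i+1}W_{i-2}W_{i-3})z_{i+1}.$$
The two terms of $\eta_i$ have the same colors. Let $\cF_K$ consist of the twenty trees
$$\la W_i,W_{i+1}\ra,\quad\la W_i,W_{i+2}\ra,\quad\la y_i,[W_{i-1},\eta_i]\ra,\quad\la y'_i,[W_{i-1},\eta_i]\ra\qquad(0\le i\le4).$$
Their supports are distinct. Those of the first two kinds have four elements, and the others are $K\setminus\{y_i'\}$ and $K\setminus\{y_i\}$. Put
$$Y=\ad(W_4W_3W_2W_1W_0)z\in\fL_K .$$

\begin{lemma}\label{walker}
\leavevmode
\begin{enumerate}
\item If the members of $\cF$ with support contained in $K$ are exactly those of $\cF_K$, then $Y^{(p)}\equiv Y$ modulo $\fR$ for all $p$.
\item Let $\tr$ be a trace with radical $I$. Suppose that any two letters of the same color in $K$ are congruent modulo $I$, and that $y_i,y_i'$ commute with $y_j,y_j'$ modulo $I$ for $i\neq j$. Then the members of $\cF_K$ are flat.
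\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $0\le i\le 4$ and $j\in\{i+1,i+2\}$. All four colors are exposed in $\la W_i,W_j\ra$. So $\fR$ contains $[y_i,[y_i',W_j]]$ and $[y_i',[y_i,W_j]]$, and hence their difference $[W_i,W_j]$.

A four-element support containing $y_i$ also contains $y_i'$. Therefore $y_i$ is exposed in $\la y_i,[W_{i-1},\eta_i]\ra$, and likewise $y_i'$ is exposed in $\la y'_i,[W_{i-1},\eta_i]\ra$. It follows that $\ad(W_iW_{i-1})\eta_i\in\fR$. By translation, these conclusions hold for all $i\in\Z$.

Put $P_i=\ad(W_iW_{i-1}W_{i-2}W_{i-3}W_{i-4})z_i$. Modulo $\fR$ we have
$$P_i\equiv\ad(W_iW_{i-1}W_{i+1}W_{i-2}W_{i-3})z_{i+1}\equiv P_{i+1}.$$
Since $P_{5p+4}=Y^{(p)}$, this proves (1).

(2) Lemma \ref{flat} (2) applies to $\la W_i,W_j\ra$. Modulo $I$, the $W_j$ commute, $W_{i+1}\equiv W_{i-4}$ and $z_{i+1}\equiv z_i$. So $\eta_i\in I$. Lemma \ref{flat} (1) now applies to $\la y_i,[W_{i-1},\eta_i]\ra=\la[y_i,W_{i-1}],\eta_i\ra$, and similarly for $y_i'$.
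\end{proof}

\subsection{The family of trees}
The set $C$ consists of three colors $A,B,O$, of $s$ colors $R_1,\dots,R_s$, and of $s$ disjoint copies $K_1,\dots,K_s$ of $K$. Let $Y_u$ be the copy of $Y$ on $K_u$. The order of $Y_1,\dots,Y_d$ will record the state, and $Y_{d+1+j}$ will carry out the $j$-th rule. The element $Y_{d+1}$ serves to make the trees flat.

For a word $\nu=u_1\cdots u_a$, let $Y_\nu$ be the word $Y_{u_1}\cdots Y_{u_a}$, and let $\bar\nu$ be the reverse of $\nu$. To the $j$-th rule $(\nu,\nu',k,k')$ we assign the element $\zeta_j\in\fL$ in Table \ref{ruletable}.

\begin{table}[htb]
\caption{The element $\zeta_j$ of a rule.}\label{ruletable}
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|}\hline
right, free & $\ad(Y_\nu)B^{(k)}-\ad(Y_{\nu'})B^{(k')}$\\ \hline
right, tested & $\ad(Y_\nu O)B^{(k)}-\ad(Y_{\nu'}O)B^{(k')}$\\ \hline
left, free & $\ad(Y_{\bar\nu})A^{(k)}-\ad(Y_{\bar\nu'})A^{(k')}$\\ \hline
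left, tested & $\ad(Y_{\bar\nu}O)A^{(k)}-\ad(Y_{\bar\nu'}O)A^{(k')}$\\ \hline
\end{tabular}
\end{table}

Call a pair $u<v$ in $\{1,\dots,s\}$ \textit{commuting} if $v>d$ or if $u$ and $v$ are joined in $\Gamma$. Let $h_1,\dots,h_e$ be distinct elements which generate $\pi$. The family $\cF$ consists of the following trees.
\begin{itemize}
\item[(F1)] The members of $\cF_{K_u}$, for $1\le u\le s$.
\item[(F2)] $\la O,Y_u\ra$, for $1\le u\le s$.
\item[(F3)] $\la y,Y_v\ra$, for each commuting pair $u<v$ and each $y\in K_u$.
\item[(F4)] $\la y,[Y_{d+1},\zeta_j]\ra$, for $1\le j\le r$ and each $y\in K_{d+1+j}$.
\item[(F5)] $\la R_u,y\ra$, for $1\le u\le s$ and each $y\in\{O\}\cup K_1\cup\dots\cup K_s$.
\item[(F6)] $\la R_1,B\ra$, $\la R_2,A\ra$ and $\sum_{a=1}^ea\,\la R_3,h_a\cdot R_1\ra$.
\end{itemize}
The supports are distinct, and none contains both $A$ and $B$.

For a configuration $\kappa=(\mu;p,q)$, let $u_1\cdots u_s$ be a word representing $\mu$, followed by $d+1,\dots,s$. We put
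\begin{equation}\label{taukappa}
\tau_\kappa=\bigl\la A^{(p)},\ \ad(Y_{u_1}R_1Y_{u_2}R_2\cdots Y_{u_s}R_sO)B^{(q)}\bigr\ra .
\end{equation}

\begin{lemma}\label{rigid}
The family $\cF$ is rigid.
\end{lemma}

\begin{proof}
The pairs with $\lk_{ij}=1$ given by (F5) and by the first two trees of (F6) form a connected graph on $C$. So the $g_i$ are all equal to one element $g$. The last tree of (F6) shows that $g$ commutes with $\sum_aah_a$. The coefficients are distinct, so $g$ commutes with every $h_a$.
\end{proof}

\begin{lemma}\label{yes}
If $\kappa\sim\kappa'$, then $\tau_\kappa-\tau_{\kappa'}\in\cR$.
\end{lemma}

\begin{proof}
We claim that in each tree of (F2)--(F5), the color written first is exposed. This is clear for (F2), (F3) and (F5). The support of a tree in (F4) meets $K_{d+2}\cup\dots\cup K_s$ only in $y$, and it contains no $R_u$. Every other support containing $y$ contains a second color of $K_{d+2}\cup\dots\cup K_s$ or some $R_u$. This proves the claim.

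An element which commutes modulo $\fR$ with all the letters of $Y_u$ commutes with $Y_u$. Hence $\fR$ contains
\begin{gather*}
[O,Y_u],\qquad[R_u,O],\qquad[R_u,Y_v]\qquad\text{for all }u,v,\\
[Y_u,Y_v]\quad\text{for commuting pairs},\qquad\ad(Y_{d+1+j}Y_{d+1})\zeta_j\quad\text{for all }j.
\end{gather*}
By Lemma \ref{walker} (1) it also contains $Y_u^{(x)}-Y_u$. Thus, modulo $\cR$, we may translate any $Y_u$ in \eqref{taukappa} by a power of $t$. We may also rearrange the word inside $\ad$, provided that we keep the order of the $R_u$ and the state spelled by $Y_1,\dots,Y_d$. In particular the choice of a word for $\mu$ does not matter.

Suppose that the $j$-th rule is a right rule and relates $\kappa=(\omega\nu;p,x+k)$ to $\kappa'=(\omega\nu';p,x+k')$. If the rule is free, rearrange the two words as
$$wY_{d+1+j}Y_{d+1}Y_\nu\quad\text{and}\quad wY_{d+1+j}Y_{d+1}Y_{\nu'},$$
with the same $w$. If it is tested, do the same but leave $O$ at the right end; in this case $x=0$. In both cases
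$$\tau_\kappa-\tau_{\kappa'}\equiv\Bigl\la A^{(p)},\ \ad(w)\bigl(\ad(Y_{d+1+j}Y_{d+1})\zeta_j\bigr)^{(x)}\Bigr\ra\equiv0\pmod{\cR}.$$
Left rules are treated in the same way, using the identity
$$\la u,\ad(v_1\cdots v_a)u'\ra=(-1)^a\la\ad(v_a\cdots v_1)u,u'\ra .$$
\end{proof}

\subsection{The trace of an equivalence class}
Let $\cK$ be an equivalence class of configurations. We define $\tr$ on a monomial to be $1$ if the monomial contains every color and has a cyclic rotation $X_{A,\alpha}\,w\,X_{B,\beta}$ with the following three properties. Otherwise we define it to be $0$.
\begin{itemize}
\item[(T1)] The color $R_1$ precedes the color $R_2$ in $w$.
\item[(T2)] Within each $K_u$, the color $y_i$ precedes $y_i'$ in $w$ for all $i$, and the color $z$ comes after the other ten.
\item[(T3)] Let $X_{O,o}$ be the letter of color $O$. Let $\mu$ be the order in which the colors $z$ of $K_1,\dots,K_d$ occur in $w$. Then $o^{-1}\alpha=t^p$ and $o^{-1}\beta=t^q$ for some $p,q\in H$ with $(\mu;p,q)\in\cK$.
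\end{itemize}
This function is invariant under cyclic rotation and under $\pi$, so it extends linearly to a trace.

\begin{lemma}\label{no}
All members of $\cF$ are flat for $\tr$. Moreover $\tr(\tau_\kappa)=1$ if $\kappa\in\cK$, and $\tr(\tau_\kappa)=0$ otherwise.
\end{lemma}

\begin{proof}
We use two observations. First, the part of $\ad(v_1\cdots v_a)B$ which ends in $B$ is the product $v_1\cdots v_aB$, and the part of $\ad(v_a\cdots v_1)A$ which begins with $A$ is $(-1)^aAv_1\cdots v_a$. Second, exactly one monomial of $Y_u$ is ordered as in (T2), and its coefficient is $1$. These observations give the value of $\tr(\tau_\kappa)$.

Next we show that $\zeta_j\in I$. Consider a right rule, and let $v$ be a monomial in the colors which do not occur in $\zeta_j$. A monomial has nonzero trace only if the color $B$ is followed cyclically by the color $A$. So we may assume that $v=X_{A,\alpha}w$. For a free rule we then have
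$$\tr(\zeta_jv)=\tr\bigl(X_{A,\alpha}wY_\nu B^{(k)}\bigr)-\tr\bigl(X_{A,\alpha}wY_{\nu'}B^{(k')}\bigr).$$
Both terms vanish unless the colors in $w$ satisfy (T1) and (T2), and $o=t^{-x}$ and $\alpha=t^{p-x}$ for some $x,p\in H$. In the remaining case the two terms record whether $(\omega\nu;p,x+k)$ and $(\omega\nu';p,x+k')$ belong to $\cK$, where $\omega$ is read from $w$. These configurations are equivalent, so the terms are equal. For a tested rule, the letter $O=X_{O,1}$ belongs to $\zeta_j$, and the same argument applies with $x=0$. Left rules are symmetric.

Conditions (T1)--(T3) involve group elements only for the colors $A$, $B$ and $O$. So any two letters of the same color in $K_u$ are congruent modulo $I$. Exchanging two consecutive letters of $w$ does not affect (T1)--(T3), unless their colors are
\begin{itemize}
\item $R_1$ and $R_2$, or
\item $y_i$ and $y_i'$ in the same $K_u$, or $z$ and another color in the same $K_u$, or
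\item the colors $z$ of $K_u$ and $K_v$, where the pair $u<v$ is not commuting.
\end{itemize}
All other pairs of letters with colors different from $A$ and $B$ therefore commute modulo $I$. Finally, (T1) gives $\tr(X_{A,\alpha}wR_1B)=0$ and $\tr(AR_2wX_{B,\beta})=0$ for all $w$. So $[R_1,B]$ and $[R_2,A]$ lie in $I$.

Now the trees in (F1) are flat by Lemma \ref{walker} (2). Those in (F2), (F3), (F5) and (F6) are flat by Lemma \ref{flat} (2). A tree in (F4) equals $\la[y,Y_{d+1}],\zeta_j\ra$, and it is flat by Lemma \ref{flat} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{simulate}]
If $\kappa\sim\kappa'$, then $L(\tau_\kappa)$ and $L(\tau_{\kappa'})$ are link-homotopic by Lemma \ref{yes} and Proposition \ref{moves}. Conversely, suppose that they are link-homotopic, and let $\cK$ be the class of $\kappa$. By Lemmas \ref{rigid} and \ref{no}, Proposition \ref{obstruction} applies to the trace of $\cK$. It gives $\tr(\tau_{\kappa'})=\tr(\tau_\kappa)=1$, so $\kappa'\in\cK$.
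\end{proof}

The class $\cK$ is used only in the proof and not in the construction of the links. For a fixed manifold and machine, $L(\tau_\kappa)$ can be computed from $\kappa=(\mu;p,q)$: we add to $L$ one box, two of whose legs run $p$ and $q$ times along a fixed loop representing $t$.

\section{Proofs of Theorems \ref{main} and \ref{pspace}}\label{proofs}

\subsection{Infinite fundamental groups}
An \textit{affine relation} on $\Z$ is given by integers $a,b,c,e$ with $a,c>0$. It relates $aj+b$ to $cj+e$ for every $j\in\Z$. Given finitely many affine relations, we write $\approx$ for the equivalence relation which they generate.

\begin{lemma}\label{affine}
For any finite set of affine relations, there are a machine with $H=\Z$ and a state $\mu_0$ such that $(\mu_0;x,0)\sim(\mu_0;y,0)$ if and only if $x\approx y$.
\end{lemma}

\begin{proof}
Add the relation $j\approx j$ to the set. Let $\Gamma$ have no edges, and take $d$ so large that we can choose distinct states $\mu_0$ and $\mu_i,\mu_i'$, with one pair for each relation. For the $i$-th relation $aj+b\approx cj+e$ we use four rules, in which $\nu$ and $\nu'$ contain all $d$ symbols:
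\begin{align*}
(\mu_0;p,0)&\sim(\mu_i;p,e),&(\mu_i;b,q)&\sim(\mu_0;0,q),\\
(\mu_i;p,q)&\sim(\mu_i';p-a,q),&(\mu_i';p,q)&\sim(\mu_i;p,q+c).
\end{align*}
The first two are tested and the last two are free. They give
$$(\mu_0;aj+b,0)\sim(\mu_i;aj+b,e)\sim(\mu_i;b,cj+e)\sim(\mu_0;0,cj+e).$$
In particular the added relation gives $(\mu_0;j,0)\sim(\mu_0;0,j)$. This proves the ``if'' part.

Conversely, consider a chain of applications of rules from $(\mu_0;x,0)$ to $(\mu_0;y,0)$. Each configuration in it with state $\mu_0$ has the form $(\mu_0;v,0)$ or $(\mu_0;0,v)$; call $v$ its value. Between two consecutive such configurations only one pair $\mu_i,\mu_i'$ occurs, and the points $(p,q)$ with state $\mu_i$ lie in one coset of $\Z(-a,c)$. This coset has at most one point with $q=e$ and at most one with $p=b$. If it has both, they are $(aj+b,e)$ and $(b,cj+e)$ for some $j$. So consecutive values are equal or are related by the $i$-th relation.
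\end{proof}

The next lemma uses the encoding of \cite{Min,Co}.

\begin{lemma}\label{counter}
For every recursively enumerable equivalence relation $E$ on $\mathbb N$, there are an integer $S>0$ and finitely many affine relations such that $2^xS\approx2^yS$ if and only if $x\mathrel Ey$.
\end{lemma}

\begin{proof}
Choose a total computable function $f$ such that $\{f(x,w)\mid w\in\mathbb N\}$ is the $E$-class of $x$. By \cite{Min}, $f$ is computed by a deterministic program with finitely many counters. Its lines are numbered $0,\dots,S-1$, and it halts at line $0$. Every other line $\sigma$ has one of two forms:
\begin{enumerate}
\item add one to a given counter and go to line $\sigma'$;
\item if a given counter is positive, subtract one from it and go to line $\sigma'$, and otherwise go to line $\sigma''$.
\end{enumerate}
We may arrange that, when started at line $1$ with any contents $(x,w,\dots)$, the program halts with contents $(f(x,w),0,\dots,0)$.

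Assign the primes $2,3,5,\dots$ to the counters. The \textit{code} of line $\sigma$ with contents $(x_1,x_2,\dots)$ is $2^{x_1}3^{x_2}\cdots S+\sigma$. If line $\sigma$ has the first form and its counter has the prime $P$, we use the relation $Sj+\sigma\approx SPj+\sigma'$. If it has the second form, we use
$$SPj+\sigma\approx Sj+\sigma',\qquad S(Pj+i)+\sigma\approx S(Pj+i)+\sigma''\quad(0<i<P).$$
We also use $Sj\approx3Sj$, which changes the second counter at line $0$, and $Sj\approx Sj+1$, which restarts the program. An integer related to a code is again a code.

If $y=f(x,w)$, then
$$2^xS\approx2^x3^wS\approx2^x3^wS+1\approx2^yS.$$
Conversely, run the program from a given code. Assign to the code the $E$-class of the first counter when line $0$ is reached, or the symbol $\infty$ if it is never reached. Every relation preserves this assignment; for the last one this is because $f(x,w)\mathrel Ex$. The code $2^xS$ is assigned the class of $x$, so $2^xS\approx 2^yS$ implies $x\mathrel Ey$.
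\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the prime decomposition and the sphere theorem \cite{He}, the infinite group $\pi$ is a nontrivial free product or is torsion-free. So it has an element $t$ of infinite order. Apply Lemma \ref{counter}, Lemma \ref{affine} and Theorem \ref{simulate}, and put
$$L_x=L(\tau_\kappa),\qquad\kappa=(\mu_0;2^xS,0).$$
This sequence is computable, and $L_x$ and $L_y$ are link-homotopic if and only if $x\mathrel Ey$. The number of components depends only on $E$.

To remove this dependence, let $E_e$ be the equivalence relation generated by the $e$-th recursively enumerable set of pairs. Declare $(e,x)$ and $(e',y)$ equivalent if $e=e'$ and $x\mathrel{E_e}y$. This is a single recursively enumerable equivalence relation on $\mathbb N^2\cong\mathbb N$. Let $n_0$ be the number of components obtained for it. Every $E$ equals some $E_e$, and the links indexed by the pairs $(e,x)$ have the required properties. The last statement of the theorem follows by choosing $E$ undecidable.
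\end{proof}

\subsection{The 3-sphere}
Now $M=S^3$ and $H=0$, so a configuration is just a state.

\begin{proof}[Proof of Theorem \ref{pspace}]
Fix a deterministic one-tape Turing machine which decides a PSPACE-complete language in polynomial space. We may assume that the head moves at every step, and that before accepting and halting the machine erases the tape and returns to the first cell. Given an input, restrict the tape to the polynomial number of cells which may be used. Encode each cell by a fixed number of bits, which record its symbol and, if the head is there, the internal state.

Let $d$ be twice the total number of bits. Let $\Gamma$ join all pairs except the pairs $\{2i-1,2i\}$. A state in the sense of Definition \ref{machine} is then a string of bits, where the $i$-th bit is the order of $2i-1$ and $2i$. A step of the Turing machine replaces one pattern of bits in two adjacent cells by another. For each possible step at each position we use the corresponding right free rule. There are polynomially many rules, and their words $\nu,\nu'$ have bounded length.

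When a rule is applied in either direction to the encoding of a tape with one head, it performs a forward or backward step. By determinism, such a step does not change whether the computation reaches the accepting tape; compare \cite{LP}. So the initial state $\kappa$ is equivalent to the accepting state $\kappa'$ exactly when the input is accepted. By Theorem \ref{simulate}, this holds exactly when $L(\tau_\kappa)$ and $L(\tau_{\kappa'})$ are link-homotopic.

It remains to draw these links in polynomial time. The number $n$ is polynomial in the length of the input, and $\cF$ consists of $O(n^2)$ trees of bounded size. Draw $U$ as the closure of the trivial braid, with the disks $D_i$ behind the strands and the legs of the boxes in front of them. Then $L$ is the closure of a pure braid with $O(n^3)$ crossings.

For the tree \eqref{taukappa}, order the strands as the colors occur in that formula. Put $R_0=A$, $R_{s+1}=B$, $Z_i=Y_{u_i}$ for $i\le s$, and $Z_{s+1}=O$. For $i<k$ put
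$$\tau_{ik}=\la R_i,\ \ad(Z_{i+1}R_{i+1}\cdots R_{k-1}Z_k)R_k\ra .$$
Then $\tau_{0,s+1}=\tau_\kappa$, and for $i<j<k$ we have
$$\partial_{R_j}\tau_{ik}=\pm[\partial_{R_j}\tau_{ij},\partial_{R_j}\tau_{jk}].$$
Brunnian braids for $\tau_{ij}$ and $\tau_{jk}$ share only the strand $R_j$, and both can be combed so that only this strand moves. Their commutator, taken in the appropriate order, is therefore a Brunnian braid for $\tau_{ik}$. The trees $\tau_{i,i+1}$ have braids of bounded length. If we always choose $j$ in the middle, then doubling $k-i$ multiplies the bound on the length by four. We obtain a braid of length $O(n^2)$ for $\tau_\kappa$, and reordering the strands costs another $O(n^2)$ crossings.
\end{proof}

\section{Invariants and algorithms}\label{appl}

We first apply the theorems to classification by invariants. A \textit{computable set of invariants} is a recursively enumerable list of algorithms, each of which computes a link-homotopy invariant whose values are finite strings. It is \textit{complete} if any two links which are not link-homotopic are distinguished by a member of the list.

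\begin{proposition}
Suppose that $\pi_1(M)$ is infinite and $n\geq n_0$.
\begin{enumerate}
\item There is an $n$-component link in $M$ whose link-homotopy class is not recognized by any algorithm.
\item There is no complete computable set of invariants for $n$-component links in $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let one class of $E$ be a recursively enumerable, nonrecursive set containing $0$, and let the other classes be single points. Then $L_0$ proves (1) for $n=n_0$. For larger $n$, add split trivial components to every $L_x$.

If a set as in (2) existed, we could search simultaneously for a piecewise linear link-homotopy and for a distinguishing invariant. One of the searches would end, which contradicts (1).
\end{proof}

\begin{proposition}
Suppose that $\mathrm{NP}\neq\mathrm{PSPACE}$. Then the following hold for links in $S^3$.
\begin{enumerate}
\item Let $\{v_w\}$ be link-homotopy invariants indexed by strings $w$, such that $v_w(D)$ is computable in polynomial time from $w$ and a diagram $D$. Then for every polynomial $P$ there are diagrams $D,D'$ which are not link-homotopic but satisfy $v_w(D)=v_w(D')$ for all $w$ of length at most $P(|D|+|D'|)$.
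\item The number of Reidemeister moves and self-crossing changes needed to pass between link-homotopic diagrams has no polynomial bound.
\end{enumerate}
\end{proposition}

\begin{proof}
If (1) failed, the complement of the problem in Theorem \ref{pspace} would be in NP. If (2) failed, the problem itself would be in NP. Both problems are PSPACE-hard, since PSPACE is closed under complement.
\end{proof}

Theorem \ref{main} also gives an undecidable problem about links in $S^3$.

\begin{proposition}
No algorithm decides whether two $(n_0+1)$-component links in $S^3$ are related by ambient isotopies and self-crossing changes of the first $n_0$ components.
\end{proposition}

\begin{proof}
Let $M$ be the exterior of an oriented unknot $K$, and let $L,L'\subset M$. If $L$ and $L'$ are link-homotopic in $M$, then $L\cup K$ and $L'\cup K$ are related as stated. Conversely, suppose that they are so related. Composing the ambient isotopies gives an orientation-preserving homeomorphism $h$ of $S^3$ which preserves the oriented knot $K$, such that $h(L)$ is link-homotopic to $L'$ in $S^3\setminus K$. We may assume that $h(M)=M$. Since $h$ preserves the meridian and the longitude of $K$, its restriction to the solid torus $M$ is isotopic to the identity. So $L$ and $L'$ are link-homotopic in $M$, and Theorem \ref{main} applies.
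\end{proof}

\begin{example}
Take the affine relations $2j\approx j$ and $2j+1\approx3j+2$. The $3x+1$ conjecture says that all positive integers are equivalent under them. The proof of Lemma \ref{affine} uses seven states and twelve rules, so we can take $d=4$ and $s=17$. We obtain explicit 207-component links $L_1,L_2,\dots$ in the solid torus, which differ only in how often one leg of one box winds around it. The conjecture holds if and only if these links are all link-homotopic.
\end{example}

\begin{remark}
We have not tried to make $n_0$ small, and we do not know the least number of components for which link-homotopy in the solid torus is undecidable. Our results do not settle decidability when $\pi_1(M)$ is finite and nontrivial, nor whether the problem in $S^3$ belongs to PSPACE.
\end{remark}

\end{document}
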